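\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\overline{\mathbb F}_p}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathbf M}
\newcommand{\one}{\mathbf 1}
\newcommand{\I}{\mathrm I}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sign}{sign}

\title{Signatures, Motives and the Standard Conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

We prove in this paper that, in positive characteristic, Grothendieck's standard conjecture of Lefschetz type follows from the Hodge index formula for algebraic cycles modulo numerical equivalence, a statement in which no cohomology theory occurs.

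\medskip

Let $X$ be a connected smooth projective variety over an algebraically closed field $k$, and let $N^i(X)$ be the space of cycles of codimension $i$ on $X$, with rational coefficients, modulo numerical equivalence. Denote by $\sigma(X)$ the signature of the intersection form on $\bigoplus_i N^i(X)$ and put $\rho(X)=\sum_i(-1)^i\dim N^i(X)$. By the \emph{index formula} we mean the identity
\begin{equation}
\sigma(X)=\rho(X).\tag{0.1}
\end{equation}
For a surface this is the Hodge index theorem. It has a companion, the \emph{index inequality}:

\medskip
\noindent $\I(k)$: \emph{if $X$ is a connected smooth projective variety of dimension $2m$ over $k$, if $L\in N^1(X)$ is ample, and if $z\in N^m(X)$ satisfies $Lz=0$, then $(-1)^m\int_X z^2\ge0$.}
\medskip

\noindent Our main result (Theorem 4) is that, for two distinct primes $p$ and $\ell$, the following are equivalent:
\begin{itemize}
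\item the index formula holds for all smooth projective varieties of characteristic $p$;
\item the index inequality holds over $\F$;
\item every smooth projective variety of characteristic $p$ satisfies, in $\ell$-adic cohomology, the standard conjectures of Lefschetz and K\"unneth type, and the standard conjecture of Hodge type in its semidefinite form.
\end{itemize}
Furthermore, it is enough to test (0.1) on the blow ups of projective spaces along a single smooth center (Proposition 3).

\medskip

Grothendieck \cite{Gr} made two conjectures. The first asks for the existence of certain cycles. The second is an inequality for cycles which are primitive in cohomology. The classical theory \cite{K1}, \cite{K3} assumes both. Our point is that the inequality implies the existence statement as soon as primitivity is understood numerically. This numerical version of the conjecture of Hodge type has been studied in its own right, see for instance \cite{An} and \cite[Conjecture 1.5]{L-P}. In characteristic zero it holds up to dimension four by Lieberman's results \cite{Li}. For abelian varieties it was proved in dimension four by Ancona \cite{An}. In any dimension it was reduced by Milne \cite{Mi1} to the Hodge conjecture for CM abelian varieties, a proof of which is given in the preprint \cite{O}.

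\medskip

The motivation comes from the work of Gillet and Soul\'e \cite{G-S}. They attach to any variety of characteristic zero a complex of motives, and hence numerical motives $W^i(X)$ and many invariants which are additive under cutting and pasting. They observe that numerical equivalence would have to imply homological equivalence for cohomology to be read off from the $W^i(X)$. One may then ask how much of Grothendieck's theory is encoded in additive invariants of numerical origin. The integers $\sigma$ and $\rho$ are two such invariants. We shall see that, in any characteristic, their equality is equivalent to the existence of a Weil cohomology which factors through numerical motives and satisfies all the standard conjectures (Corollary 1). We also show that an identity stated in \cite[3.3.2]{G-S} is in fact equivalent to the coincidence of numerical and homological equivalence (Proposition 4).

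\medskip

The proof has three steps. First we get the hard Lefschetz theorem for $N^*(X)$ from positivity on hypersurface sections (Theorem 1). This pattern of induction is that of McMullen \cite{Mc} and de Cataldo--Migliorini \cite{C-M1}. In cohomology it rests on the weak Lefschetz theorem, which is unknown for $N^*(X)$; we use instead Kleiman's theorem on smoothing cycles. Next we apply Theorem 1 to products. Together with Jannsen's semisimplicity theorem, this gives each simple numerical motive a weight and shows that it is self-dual up to twist (Theorem 3). The use of semisimplicity here is inspired by Smirnov's proof that the Lefschetz conjecture holds when numerical and homological equivalence agree \cite{Sm}. Over $\F$, self-duality forces these weights to be the cohomological ones, and the Lefschetz conjecture follows. Finally we pass from $\F$ to arbitrary fields by deforming cycles. This last step adapts an argument of Abdulali \cite{Ab} and Andr\'e \cite{A1}, see also \cite{A3} and \cite{Mi2}, and we claim no originality for its principle.

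\medskip

Three limitations should be kept in mind. Our results are implications between conjectures, and we do not prove (0.1). We do not deduce from (0.1) that numerically trivial cycles vanish in $\ell$-adic cohomology, which is what separates the semidefinite form of the conjecture of Hodge type from the definite one. And in characteristic zero we obtain the Lefschetz conjecture for singular cohomology only for those varieties whose K\"unneth projectors are algebraic (Proposition 1).

\medskip

Section 1 deals with the rings $N^*(X)$ and Section 2 with numerical motives; cohomology plays no role in the arguments there. Section 3 contains the comparison with $\ell$-adic cohomology and the main theorem. Section 4 is about additive invariants and weight complexes.

\section{Positivity modulo numerical equivalence}

\subsection{Notation}
All ground fields are algebraically closed. In Sections 1 to 3, unless we say otherwise, varieties are connected, smooth and projective. Cycles have rational coefficients. The graded algebra $N^*(X)$ is finite dimensional \cite[Theorem 3.5]{K1} and contravariant in $X$. By definition, the pairing $\int_X xy$ on it is perfect.

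Let $n=\dim X$ and let $L$ be an ample class. When $2i\le n$ we put
\[
q_L(x,y)=(-1)^i\int_X L^{n-2i}xy\quad\text{for }x,y\in N^i(X),
\]
and we let $P^i(X)\subset N^i(X)$ be the kernel of $L^{n-2i+1}$. We say that $X$ satisfies HL if $L^{n-2i}:N^i(X)\to N^{n-i}(X)$ is bijective for all such $L$ and $i$. We say that $X$ satisfies HR if $q_L$ is positive definite on $P^i(X)$ for all such $L$ and $i$.

Suppose $X$ satisfies HL. Then $q_L$ is nondegenerate on $N^i(X)$, and there is an orthogonal decomposition $N^i(X)=\bigoplus_{j\le i}L^{i-j}P^j(X)$. So $q_L$ is nondegenerate on $P^i(X)$, and \emph{to prove HR it suffices to show that $q_L$ is positive semidefinite on each $P^i(X)$}. When $n=2m$, the same decomposition gives
\begin{equation}
\rho(X)-\sigma(X)=\sum_{i=0}^m(-1)^i\Big(\dim P^i(X)-\sign\big(q_L|P^i(X)\big)\Big).\tag{1.1}
\end{equation}
When $n$ is odd, $\rho(X)=\sigma(X)=0$ by duality.

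\subsection{Hypersurface sections}
We need two facts, both valid in any characteristic. Let $X$ have dimension $n$, let $L$ be an ample divisor, and assume $2i<n$.
\begin{itemize}
\item Every cycle of dimension $i$ on $X$ is rationally equivalent to a $\Q$-linear combination of smooth closed subvarieties \cite[Theorem 5.8]{K2}.
\item Every smooth closed subvariety of dimension $i$ lies in a smooth member of $|dL|$ for some $d>0$ \cite[Theorem 7]{K-A}.
\end{itemize}

\begin{lemma}
If all varieties of dimension $n-1$ over $k$ satisfy HR, then all varieties of dimension $n$ over $k$ satisfy HL.
\end{lemma}

\begin{proof}
Since $N^i(X)$ and $N^{n-i}(X)$ are dual, we only have to prove that $L^{n-2i}$ is injective. We may assume $0<2i<n$. Let $x\in N^i(X)$ be such that $L^{n-2i}x=0$.

Let $Z\subset X$ be a smooth closed subvariety of dimension $i$, and choose a smooth $Y\in|dL|$ containing $Z$. It is connected, since $n\ge3$. As $n-2i=\dim Y-2i+1$, the restriction $x|_Y$ lies in $P^i(Y)$. Moreover
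\[
\int_Y L^{n-1-2i}x^2=d\int_X L^{n-2i}x^2=0 .
\]
By HR on $Y$ we get $x|_Y=0$, hence $\int_Z x=0$. The classes of such $Z$ span $N^{n-i}(X)$, so $x=0$.
\end{proof}

\begin{theorem}
If $\I(k)$ holds, every variety over $k$ satisfies HL and HR.
\end{theorem}

\begin{proof}
We first show that $q_L$ is always positive semidefinite on $P^i(X)$. Let $x\in P^i(X)$ and $r=n-2i$. The variety $X\times\PP^r$ has dimension $2(i+r)$. Let $\eta$ be the hyperplane class of $\PP^r$ and put
\[
z=\sum_{j=0}^r(-1)^jL^jx\,\eta^{r-j}\in N^{i+r}(X\times\PP^r).
\]
The class $L+\eta$ is ample, and $(L+\eta)z=x\eta^{r+1}+(-1)^rL^{r+1}x=0$. Therefore $\I(k)$ gives
\[
0\le(-1)^{i+r}\int z^2=(r+1)\,q_L(x,x).
\]

Now we argue by induction on $n$, the case $n=0$ being trivial. If HR holds in dimension $n-1$, then HL holds in dimension $n$ by Lemma 1. Then HR holds in dimension $n$, by the inequality above and 1.1.
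\end{proof}

\subsection{The signature}
Without a weak Lefschetz theorem, we do not know that a primitive class stays primitive on a given hyperplane section. This is true, however, on the generic one.

\begin{lemma}
Let $X$ be a variety of dimension at least two and $L$ a very ample divisor. Let $K$ be the function field of the projective space $|L|$, and let $Y\subset X_{\overline K}$ be the geometric generic member of $|L|$. If $v$ is a cycle on $X$ such that $Lv$ is numerically trivial, then $v|_Y$ is numerically trivial.
\end{lemma}

\begin{proof}
The universal divisor in $X\times|L|$ is a projective bundle over $X$. Its Chow ring is generated over $CH^*(X)$ by the hyperplane class of $|L|$, which vanishes on the generic fiber $Y_K$. Hence $CH^*(X)\to CH^*(Y_K)$ is onto.

A cycle $y$ on $Y$ is defined over a finite extension $K'$ of $K$. Its direct image in $CH^*(Y_K)$ is the restriction of some $u\in CH^*(X)$. By the projection formula,
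\[
[K':K]\int_Y vy=\int_X Lvu=0.\qedhere
\]
\end{proof}

\begin{theorem}
Let $p$ be zero or a prime. The index formula (0.1) holds for all varieties over all algebraically closed fields of characteristic $p$ if and only if $\I(k)$ holds for all these fields $k$.
\end{theorem}

\begin{proof}
The inequality implies the formula, by Theorem 1 and (1.1). Conversely, assume (0.1). We prove HL and HR by induction on $n=\dim X$, for all the fields at once. This will imply $\I(k)$.

Lemma 1 gives HL for $X$, and $q_L$ is clearly positive on $P^0(X)$. Let $x\in P^i(X)$ with $0<2i<n$. We may assume that $L$ is very ample. Apply Lemma 2 to $v=L^{n-2i}x$, after lifting $x$ to a cycle. We find that $x|_Y$ lies in $P^i(Y)$. By the induction hypothesis over $\overline K$,
\[
q_L(x,x)=q_L(x|_Y,x|_Y)\ge0 .
\]
So $q_L$ is positive definite on $P^i(X)$ whenever $2i<n$. If $n$ is odd we are done. If $n=2m$, all terms of the sum in (1.1) with $i<m$ vanish. By (0.1) the last one vanishes too, which means that $q_L$ is positive definite on $P^m(X)$.
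\end{proof}

\section{The weights of numerical motives}

\subsection{}
Let $\M$ be the category of motives over $k$ for numerical equivalence, with rational coefficients and with the Lefschetz motive $\one(-1)$ inverted. The motive $h(X)$ is contravariant in $X$. If $n=\dim X$, then
\[
\Hom(h(X),h(X')(e))=N^{n+e}(X\times X'),\qquad h(X)^\vee=h(X)(n).
\]
This is a rigid tensor category with $\End(\one)=\Q$. It is abelian and semisimple by Jannsen's theorem \cite{J}. We write $\tr$ for the categorical trace and put $\chi(M)=\tr(\mathrm{id}_M)$. Multiplication by a divisor class $L$ is a morphism $L:h(X)\to h(X)(1)$.

\begin{theorem}
Assume $\I(k)$. One can attach to each simple object $S$ of $\M$ an integer $w(S)$, its weight, with $w(\one)=0$ and $w(S(-1))=w(S)+2$, so that the following holds.
\begin{enumerate}
\item[i)] Let $X$ be a variety of dimension $n$, and let $h^j(X)$ be the sum of the simple subobjects of weight $j$ in $h(X)$. Then $h^j(X)=0$ unless $0\le j\le 2n$. For any ample $L$ and any $j\le n$, the morphism
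\[
L^{n-j}:h^j(X)\to h^{2n-j}(X)(n-j)
\]
is an isomorphism.
\item[ii)] If $S$ and $S'$ are simple, all simple subobjects of $S\otimes S'$ have weight $w(S)+w(S')$.
\item[iii)] If $S$ is simple of weight $w$, then $S^\vee\simeq S(w)$ and $(-1)^w\chi(S)>0$.
\item[iv)] There is a Weil cohomology on varieties over $k$ for which homological equivalence is numerical equivalence, and which satisfies the hard Lefschetz theorem and the standard conjectures of K\"unneth, Lefschetz and Hodge type.
\end{enumerate}
\end{theorem}

The proof occupies 2.2 to 2.5.

\subsection{}
Given a simple object $S$ and an integer $r\ge0$, call \emph{string} of type $(S,r)$ the object
\[
\Sigma=S\oplus S(-1)\oplus\dots\oplus S(-r),
\]
equipped with the morphism $\Sigma\to\Sigma(1)$ which sends $S(-a)$ identically to $S(-a-1)(1)$ for $a<r$, and kills $S(-r)$.

The twists of $S$ are pairwise non-isomorphic, since $\Hom(h(X),h(X)(e))=0$ when $|e|>n$. For an ample class $L$, consider $\bigoplus_a\Hom(S,h(X)(a))$. This is a finite dimensional graded vector space over the division algebra $\End(S)$, on which $L$ acts as a nilpotent operator of degree one. It is therefore a sum of graded Jordan blocks. By semisimplicity it follows that $(h(X),L)$ is a direct sum of strings.

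Let $\Sigma$ be a string of type $(S,r)$ in $(h(X),L)$. Let $\Sigma'$ be a string of type $(S(-c),r')$ in $(h(X'),L')$, where $X'$ has dimension $n'$ and $L'$ is ample. We claim that
\begin{equation}
n'-r'=n-r+2c.\tag{2.1}
\end{equation}
Indeed, multiplication by the ample class $L+L'$ on
\[
N^*(X\times X')=\bigoplus_e\Hom(h(X),h(X')(e))
\]
is the map $f\mapsto f\circ L+L'\circ f$. So $V=\bigoplus_e\Hom(\Sigma,\Sigma'(e))$ is a graded subspace stable under $L+L'$, and it has a stable graded complement. By Theorem 1 the variety $X\times X'$ satisfies HL. Hence the codimensions in which $V$ is non-zero are symmetric about $(n+n')/2$. These codimensions are the integers $n+e$ with $c-r\le e\le c+r'$. Thus $2n+2c+r'-r=n+n'$, which is (2.1).

Every simple object is of the form $S(-c)$, where $(S,r)$ is the type of a string in some $(h(X),L)$. We put
\[
w(S(-c))=n-r+2c .
\]
By (2.1) this does not depend on the choices made. Taking for $X$ a point, we get $w(\one)=0$. The terms of a string of type $(S,r)$ in $h(X)$ have weights $n-r,\,n-r+2,\dots,n+r$, and $r\le n$ because $L^{n+1}=0$. This proves i).

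\subsection{}
To prove ii) we may twist $S$ and $S'$. So we assume that there are strings $\Sigma$ of type $(S,r)$ in $(h(X),L)$ and $\Sigma'$ of type $(S',r')$ in $(h(X'),L')$. Put $N=n+n'$ and $R=r+r'$.

The object $\Sigma\otimes\Sigma'$ is a direct summand of $(h(X\times X'),L+L')$, and it is killed by $(L+L')^{R+1}$. By i), its weights lie between $N-R$ and $N+R$. On the subobject $S\otimes S'$, the morphism $(L+L')^R$ equals $\binom Rr L^r\otimes L'^{r'}$, so it is injective there. Any weight $w$ of $S\otimes S'$ therefore satisfies $w+2R\le N+R$. We conclude that $w=N-R=w(S)+w(S')$.

\subsection{}
Assertion iii) is also invariant under twisting. So let $(S,r)$ be the type of a string in $(h(X),L)$, and let $w=n-r$. Denote by $P$ the kernel of $L^{r+1}$ in $h^w(X)$. It contains $S$, and $h^w(X)=P\oplus L(h^{w-2}(X)(-1))$.

Compose the product of $h(X)$ with $L^r$ and with the degree map $h(X)\to\one(-n)$. We get a symmetric pairing
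\[
\phi:h^w(X)\otimes h^w(X)\to\one(-w).
\]
By ii), Poincar\'e duality pairs $h^w(X)$ perfectly with $h^{2n-w}(X)$. So $\phi$ is perfect by i). The two summands of $h^w(X)$ above are orthogonal, hence $\phi$ is perfect on $P$.

Let $f\mapsto f^\dagger$ be the adjunction defined by $\phi$ on $\End(P)$, and let $\gamma:\one(-w)\to P\otimes P$ be the copairing inverse to $\phi$. The map $f\mapsto z_f=(f\otimes1)\gamma$ is an isomorphism
\[
\End(P)\simeq\Hom(\one(-w),P\otimes P)\subset N^w(X\times X).
\]
Let $L_1$ and $L_2$ be the two inverse images of $L$ on $X\times X$. Both $L_1^{r+1}$ and $L_2^{r+1}$ kill $z_f$, and $2n-2w=2r$. Hence $z_f$ is primitive for $L_1+L_2$, and
\[
\int(L_1+L_2)^{2r}z_f^2=\binom{2r}{r}\int L_1^rL_2^r\,z_f^2=\binom{2r}{r}\tr(f^\dagger f).
\]
For the last equality, note that $\int L_1^rL_2^rz_f^2$ is the contraction of $z_f\otimes z_f$ by two copies of $\phi$. This contraction is $\tr(f^\dagger f)$ for any object with a perfect symmetric pairing in a tensor category.

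Since $X\times X$ satisfies HR, we get
\[
(-1)^w\tr(f^\dagger f)>0\qquad\text{for all non-zero } f\in\End(P).
\]
Let $e$ be the projector onto the isotypic component of type $S$ in $P$. Then $e^\dagger$ is the projector onto the component of type $S^\vee(-w)$. As $e^\dagger e\ne0$, these components coincide. So $S^\vee\simeq S(w)$, $e^\dagger=e$ and $(-1)^w\tr(e)>0$. Since $\tr(e)$ is a positive multiple of $\chi(S)$, this proves iii).

\subsection{}
By ii), the weights define a grading of the tensor category $\M$. Multiply the commutativity constraint by $(-1)^{ww'}$ on the product of two objects of weights $w$ and $w'$. By iii), every object $M$ now has a non-negative rational dimension. This dimension is an integer, because $\binom{\dim M}{a}=\dim\bigwedge^aM$ is non-negative for all $a$.

A theorem of Deligne \cite[7.1]{D3} says that a rigid abelian tensor category with $\End(\one)=\Q$, in which all dimensions are non-negative integers, has an exact faithful tensor functor $\omega$ to vector spaces over some field. Put $H^j(X)=\omega(h^j(X))$.

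The isomorphism $L^n:h^0(X)\to h^{2n}(X)(n)$ factors through the motive of a finite set of points. So $h^0(X)$ is a sum of copies of $\one$, and it equals $\one$ since $N^0(X)=\Q$. The K\"unneth formula, Poincar\'e duality and cycle classes are then inherited from $\M$, and $H^*$ is a Weil cohomology (see \cite[4.2.5]{A2}).

Because $\omega$ is faithful, homological equivalence for $H^*$ is numerical equivalence. The projectors onto the $h^j(X)$ and the inverses of the isomorphisms in i) are morphisms in $\M$, so they are algebraic. The conjecture of Hodge type for $H^*$ is the property HR of Theorem 1. This proves iv). \qed

\section{The standard conjecture of Lefschetz type}

\subsection{Comparison with a given cohomology}
Let $H^*$ be a Weil cohomology satisfying the hard Lefschetz theorem, for instance $\ell$-adic cohomology \cite[4.1.1]{D2}. We trivialize Tate twists in cohomology. For a variety $X$ of dimension $n$, consider the following statements.
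\begin{itemize}
\item $C(X)$: the projectors $\pi_j$ of $H^*(X)$ onto $H^j(X)$ are algebraic.
\item $B(X)$: for $L$ ample and $j\le n$, the inverse of $L^{n-j}:H^j(X)\to H^{2n-j}(X)$ is algebraic.
\item $\mathrm{Hdg}_{\ge0}(X)$: if $L$ is ample and $x$ is a cycle of codimension $i\le n/2$ such that $L^{n-2i+1}x$ is homologically trivial, then $q_L(x,x)\ge0$.
\end{itemize}
We shall use the following facts from \cite[\S2]{K1} and \cite[Theorem 4-1]{K3}. The statement $B(X)$ holds as soon as, for each $j\le n$, some algebraic correspondence induces an isomorphism $H^{2n-j}(X)\to H^j(X)$. It implies $C(X)$. It also implies, for every ample $L$, that the operator of degree $-2$ which completes $L$ to an $\mathfrak{sl}_2$-triple is algebraic.

\begin{proposition}
\leavevmode
\begin{enumerate}
\item[i)] If $\I(k)$ holds, then $C(X)$ implies $B(X)$ for each variety $X$ over $k$.
\item[ii)] If $B(X)$ and $\mathrm{Hdg}_{\ge0}(X)$ hold for all varieties over $k$, then $\I(k)$ holds.
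\end{enumerate}
\end{proposition}

\begin{proof}
i) The numerical classes of the $\pi_j$ define a decomposition $h(X)=\bigoplus M_j$ in $\M$, with $M_j^\vee=M_{2n-j}(n)$. Let $S\subset M_j$ be simple of weight $w$. By Theorem 3 iii), $S(w)$ is a direct summand of both $M_j(w)$ and $M_{2n-j}(n)$. So there is a cycle $\gamma$ of codimension $2n-w$ on $X\times X$ such that $\pi_{2n-j}\gamma\pi_j$ is not numerically trivial.

This correspondence is then non-zero in cohomology. But $\gamma$ raises degrees by $2(n-w)$. Therefore $j+2(n-w)=2n-j$, that is, $w=j$. We have shown that $M_j=h^j(X)$.

Let $j\le n$. By Theorem 3 i) there is a correspondence $\theta$, with $\theta=\pi_j\theta\pi_{2n-j}$ in cohomology, such that
\[
u=\pi_j-\theta L^{n-j}\pi_j
\]
is numerically trivial. All powers $u^a$ with $a\ge1$ are numerically trivial, and they act by zero outside $H^j(X)$. By the Lefschetz trace formula their traces on $H^j(X)$ vanish, so $u$ is nilpotent in cohomology. The inverse of $L^{n-j}$ is then given by the finite sum $(1+u+u^2+\cdots)\theta$.

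ii) Let $\dim X=2m$, and let $z$ be a cycle of codimension $m$ with $Lz$ numerically trivial. Let $\theta$ be a correspondence inducing the inverse of $L^2:H^{2m-2}(X)\to H^{2m+2}(X)$. The cycle $z'=z-L\,\theta(Lz)$ is numerically equivalent to $z$, and $Lz'$ is homologically trivial. It remains to apply $\mathrm{Hdg}_{\ge0}(X)$ to $z'$.
\end{proof}

From Theorem 2, Theorem 3 iv) and Proposition 1 ii) we get:

\begin{corollary}
Let $p$ be zero or a prime. The index formula holds for all varieties of characteristic $p$ if and only if, over every algebraically closed field of characteristic $p$, there is a Weil cohomology as in Theorem 3 iv).
\end{corollary}

\subsection{A consequence of the decomposition theorem}
In 3.2 and 3.3 the ground field is $\F$, and $H^*$ is \'etale cohomology with coefficients in $\Ql$. A class or an operator will be called \emph{$\Ql$-algebraic} if it is a $\Ql$-linear combination of algebraic ones. The degeneration of ample classes in the next proof is the one used in \cite{C-M2}.

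\begin{lemma}
Let $W$ be a variety satisfying $B(W)$. Let $f:W\to T$ be a morphism to an integral projective scheme of dimension $b$, and let $\alpha$ be the inverse image of an ample class on $T$. There is a $\Ql$-algebraic operator $G$ of degree $-2b$ on $H^*(W)$ such that
\[
\alpha^b\,G\,\alpha^b=\alpha^b .
\]
\end{lemma}

\begin{proof}
Let $N=\dim W$ and let $L$ be ample on $W$. By \cite[5.4.4, 5.4.5, 5.4.10]{B-B-D}, there is a decomposition $Rf_*\Ql[N]\simeq\bigoplus_iK_i[-i]$ with $K_i$ perverse, such that, for $a\ge0$, the maps
\[
L^a:K_{-a}\to K_a\qquad\text{and}\qquad\alpha^a:H^{-a}(T,K_i)\to H^a(T,K_i)
\]
are isomorphisms. Put $H^{i,j}=H^j(T,K_i)\subset H^{N+i+j}(W)$. This space is zero when $|j|>b$.

The operator $\alpha$ has bidegree $(0,2)$. There are no extensions of negative degree between perverse sheaves, so $L=\sum_{r\ge0}L_r$ with $L_r$ of bidegree $(2-r,r)$. The operator $L_0$ commutes with $\alpha$ and has the Lefschetz property for the index $i$, while $\alpha$ has it for the index $j$. They define two commuting $\mathfrak{sl}_2$-triples. Their lowering operators $\Lambda_1$ and $\Lambda_2$ have bidegrees $(-2,0)$ and $(0,-2)$.

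The operators $e$ of degree two on $H^*(W)$ having the Lefschetz property form a Zariski open set. On this set the lowering operator $\Lambda(e)$ is a regular function of $e$. Indeed, it is the only operator of degree $-2$ solving the linear equation $[e,\Lambda]=\deg-N$. The operator $\alpha+L_0$ lies in this open set, and $\Lambda(\alpha+L_0)=\Lambda_1+\Lambda_2$.

Put $e(t)=\alpha+\sum_rt^rL_r$. For $t\in\Q^*$, let $\delta_t$ be multiplication by $t^j$ on $H^{i,j}$. Then
\[
e(t)=\delta_t(L+t^{-2}\alpha)\delta_t^{-1}.
\]
The operator $\alpha^b$ kills $H^{i,j}$ unless $j=-b$, and its image lies in $\bigoplus_iH^{i,b}$. Hence $\alpha^b\delta_t=\delta_t^{-1}\alpha^b=t^{-b}\alpha^b$, and
\[
\alpha^b\Lambda(e(t))^b\alpha^b=t^{-2b}\,\alpha^b\Lambda(L+t^{-2}\alpha)^b\alpha^b .
\]
Let $A$ be the vector space of $\Ql$-algebraic operators of degree $-2b$. Since $L+t^{-2}\alpha$ is ample, $B(W)$ shows that the right hand side lies in the linear subspace $\alpha^bA\alpha^b$. The left hand side is a rational function of $t$ which is regular at $0$. So its value at $0$ lies in $\alpha^bA\alpha^b$ as well. By the representation theory of $\mathfrak{sl}_2$, this value is
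\[
\alpha^b(\Lambda_1+\Lambda_2)^b\alpha^b=\alpha^b\Lambda_2^b\alpha^b=(b!)^2\alpha^b .\qedhere
\]
\end{proof}

\subsection{Deformation of cycles}

\begin{proposition}
Assume $B(W)$ for all varieties $W$ over $\F$. Let $S$ be a smooth connected affine scheme over $\F$ and $s$ a closed point of $S$. Let $g:\mathcal Y\to S$ be a smooth projective morphism with connected fibers. Any algebraic class $\xi\in H^{2j}(\mathcal Y_s)$ which is invariant under $\pi_1(S,s)$ is the restriction of a $\Ql$-algebraic class on $\mathcal Y$.
\end{proposition}

\begin{proof}
Extend $g$ to a morphism of integral projective schemes $\overline{\mathcal Y}\to T$, where $S$ is open in $T$ and has inverse image $\mathcal Y$. Let $b=\dim T$. By \cite[4.1]{dJ} there is a generically finite surjection $W\to\overline{\mathcal Y}$ with $W$ smooth, projective and connected. Denote by $f:W\to T$ the composite, and put $U=f^{-1}(S)$. The induced map $\pi:U\to\mathcal Y$ is proper. If $d$ is its degree, then $\pi_*\pi^*=d$.

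Let $J$ be the subspace of $\pi_1(S,s)$-invariants in the even cohomology of $\mathcal Y_s$. It has the following two properties.

\smallskip
a) \emph{The Poincar\'e pairing is nondegenerate on $J$.} This holds because the monodromy representation is semisimple \cite[3.4.1 iii)]{D2}.

\smallskip
b) \emph{For each $\eta\in J$ of degree $m$, there are classes $v_\eta\in H^m(\mathcal Y)$ and $u_\eta\in H^m(W)$ such that $v_\eta|_{\mathcal Y_s}=\eta$ and $u_\eta|_U=\pi^*v_\eta$.} To see this, note that the Leray spectral sequence of $g$ degenerates \cite{D1}, so $\eta$ is the restriction of a class $v_\eta$. Descend the geometric situation to a finite field. Since $H^m(\mathcal Y_s)$ is pure of weight $m$, we may replace $v_\eta$ by its component of weight $m$ for Frobenius. The group $H^{m+1}_{W-U}(W)$ is dual, up to twist, to a cohomology group of the proper scheme $W-U$, and so its weights are at least $m+1$ \cite[3.3.4]{D2}. Therefore $\pi^*v_\eta$ extends to $W$.

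\smallskip
For $u$ in the even cohomology of $W$, put
\[
r(u)=\big(\pi_*(u|_U)\big)|_{\mathcal Y_s}\in J .
\]
The graph of $\pi$ is closed in $W\times\mathcal Y$, and $r$ is induced by the restriction of its class to $W\times\mathcal Y_s$. So the transpose ${}^tr$ sends algebraic classes to algebraic classes. Note also that $r(u_\eta)=d\,\eta$.

Let $[s]\in H^{2b}_c(S)=H^{2b}(T)$ be the class of the point $s$. For $\eta\in J$, the projection formula gives
\[
\int_{\mathcal Y_s}r(u)\,\eta=\int_{\mathcal Y}\pi_*(u|_U)\,v_\eta\,g^*[s]=\int_Wu\,u_\eta\,f^*[s].
\]
With $\alpha$ as in Lemma 3, we have $\alpha^b=c\,f^*[s]$ for some rational $c>0$. Therefore
\begin{equation}
c\int_{\mathcal Y_s}r(u)\,\eta=\int_W\alpha^b\,u\,u_\eta .\tag{3.1}
\end{equation}

Taking $\eta=\xi$, we see that $\alpha^bu_\xi=c\cdot{}^tr(\xi)$ is algebraic. Let $G$ be as in Lemma 3. The class $u'=G\alpha^bu_\xi$ is $\Ql$-algebraic, and $\alpha^b(u'-u_\xi)=0$. By (3.1), the element $r(u'-u_\xi)$ of $J$ is orthogonal to $J$. It vanishes by a). So $\xi$ is the restriction of $d^{-1}\pi_*(u'|_U)$.
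\end{proof}

\subsection{The main theorem}

\begin{theorem}
Let $p$ and $\ell$ be distinct primes. The following assertions are equivalent.
\begin{enumerate}
\item[i)] $\sigma(X)=\rho(X)$ for every variety $X$ over every algebraically closed field of characteristic $p$.
\item[ii)] $\I(\F)$ holds.
\item[iii)] Every variety $X$ over every algebraically closed field of characteristic $p$ satisfies $B(X)$, $C(X)$ and $\mathrm{Hdg}_{\ge0}(X)$ in $\ell$-adic cohomology.
\end{enumerate}
When they hold, equality occurs in $\mathrm{Hdg}_{\ge0}(X)$ only for numerically trivial cycles.
\end{theorem}

\begin{proof}
Theorem 2 shows that i) implies ii). Assume iii). By Proposition 1 ii), $\I(k)$ holds for all $k$ of characteristic $p$. Then i) follows from Theorem 2, and the last assertion from Theorem 1.

It remains to deduce iii) from ii). Katz and Messing proved $C(X)$ for every variety over $\F$ \cite[Theorem 2]{K-M}. By Proposition 1 i), $B(X)$ therefore holds for every variety over $\F$.

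Now let $X$ be a variety of dimension $n$ over any algebraically closed field $k\supset\F$. There are a smooth connected affine $\F$-scheme $S$, a point $\operatorname{Spec}k\to S$, and a smooth projective morphism $\varphi:\mathcal X\to S$ with connected fibers, such that $X=\mathcal X_k$. Fix a relatively ample class $L$, a closed point $s\in S$ and an integer $j\le n$.

The inverse of $L^{n-j}:H^j(\mathcal X_s)\to H^{2n-j}(\mathcal X_s)$ is a class
\[
\xi\in H^j(\mathcal X_s)\otimes H^j(\mathcal X_s)\subset H^{2j}(\mathcal X_s\times\mathcal X_s).
\]
It is invariant under monodromy, and it is algebraic by $B(\mathcal X_s)$ and $C(\mathcal X_s)$. Apply Proposition 2 to $\mathcal Y=\mathcal X\times_S\mathcal X$. We get cycles $\theta_a$ of codimension $j$ on $\mathcal Y$ and scalars $c_a\in\Ql$ such that $\sum c_a\theta_a$ induces an isomorphism $H^{2n-j}(\mathcal X_s)\to H^j(\mathcal X_s)$.

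The determinant of this map is a polynomial in the $c_a$ which is not identically zero. So we can choose the $c_a$ in $\Q$ and still have an isomorphism. The resulting cycle induces a morphism of lisse sheaves $R^{2n-j}\varphi_*\Q_\ell\to R^j\varphi_*\Q_\ell$. It is invertible at $s$, hence everywhere. In particular an algebraic correspondence induces an isomorphism $H^{2n-j}(X)\to H^j(X)$. By 3.1, this gives $B(X)$ and $C(X)$.

Finally, let $L$ and $x$ be as in $\mathrm{Hdg}_{\ge0}(X)$. We may choose $\mathcal X\to S$ so that both extend to $\mathcal X$, with $L$ relatively ample. The class of $L^{n-2i+1}x$ is a section of a lisse sheaf on $S$ which vanishes at one geometric point, so it vanishes at $s$. Hence the restriction $x_s$ lies in $P^i(\mathcal X_s)$, and $q_L(x,x)=q_L(x_s,x_s)\ge0$ by Theorem 1.
\end{proof}

\section{Additive invariants and weight complexes}

\subsection{Blow ups}

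\begin{proposition}
\leavevmode
\begin{enumerate}
\item[i)] If $k$ has characteristic zero, $\sigma$ and $\rho$ extend uniquely to all reduced separated $k$-schemes of finite type in such a way that $\sigma(X)=\sigma(Z)+\sigma(X-Z)$ and $\rho(X)=\rho(Z)+\rho(X-Z)$ for every closed $Z\subset X$.
\item[ii)] In any characteristic, if (0.1) holds for all blow ups of projective spaces over $k$ along smooth connected centers, it holds for all smooth projective varieties over $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X$ be smooth and projective. Let $X'$ be its blow up along a smooth connected subvariety $Z$ of codimension $c$, and let $E$ be the exceptional divisor. The decomposition of the motive of a blow up \cite{Ma} gives
\[
N^*(X')=N^*(X)\oplus\bigoplus_{a=1}^{c-1}E^a\cdot N^*(Z),
\]
where the first summand is orthogonal to the others. The intersection number of $E^ay$ and $E^{a'}y'$ is zero if $a+a'<c$, and it is $(-1)^{c-1}\int_Zyy'$ if $a+a'=c$. So only the term $a=c/2$ can change the signature.

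Let $\mu$ stand for either $\sigma$ or $\rho$. We find that $\mu(X')-\mu(X)$ equals $-\mu(Z)$ if $c$ is even, and zero if $c$ is odd. The projective bundle formula shows in the same way that $\mu(E)$ is zero if $c$ is even, and $\mu(Z)$ if $c$ is odd. In both cases
\[
\mu(X')-\mu(E)=\mu(X)-\mu(Z).
\]
In characteristic zero these relations, together with additivity for disjoint unions, present the Grothendieck group of varieties \cite{Bi}. This proves i).

For ii), embed a given variety $Z$ in a projective space $X$ with even codimension $c\ge2$. Since $\sigma(X)=\rho(X)$, we get $\sigma(X')-\rho(X')=\rho(Z)-\sigma(Z)$.
\end{proof}

\subsection{The motives $W^i(X)$}
Let $k=\mathbb C$, and let $X$ be any reduced separated scheme of finite type over $k$. Its weight complex $W(X)$ is a bounded complex of Chow motives \cite[Theorem 2]{G-S}. Applying $H^m(-,\Q)$ to it termwise gives a complex whose $i$-th cohomology is $\gr^W_mH^{m+i}_c(X,\Q)$ \cite[Theorem 3]{G-S}. Let $W^i(X)$ be the $i$-th cohomology of the image of $W(X)$ in $\M$. In \cite[3.3.2]{G-S} one finds, up to a misprint in the index of $\gr^W$, the identity
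\begin{equation}
\chi(W^i(X))=\sum_m(-1)^m\dim\gr^W_mH^{m+i}_c(X,\Q).\tag{4.1}
\end{equation}
Its alternating sum over $i$ holds unconditionally. Each individual identity lies much deeper.

\begin{proposition}
The identity (4.1) holds for all $X$ and $i$ if and only if numerical and homological equivalence coincide on all smooth projective complex varieties. It suffices to consider $i=0$ and $X$ open in a product of Grassmannians.
\end{proposition}

\begin{proof}
If the two equivalence relations coincide, singular cohomology is a functor on $\M$. It is exact since $\M$ is semisimple, and (4.1) follows.

Conversely, let $z$ be a numerically trivial cycle on a smooth projective variety $Y$. The Chern character $K_0(Y)_\Q\to CH^*(Y)_\Q$ is onto. So $z$ is a polynomial in the Chern classes of finitely many globally generated vector bundles, among which we include a very ample line bundle. These bundles define a closed embedding of $Y$ in a product of Grassmannians $G$, and $z$ is the restriction of a cycle on $G$.

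Let $X=G-Y$. By \cite[Theorem 2 iii)]{G-S}, $W(X)$ is the restriction map from the motive of $G$ to that of $Y$, placed in degrees $0$ and $1$. The motive of $G$ is a sum of powers of $\one(-1)$, and $N^*(G)=H^*(G,\Q)$. So (4.1) for $i=0$ reads
\[
\dim\ker\big(N^*(G)\to N^*(Y)\big)=\dim\ker\big(H^*(G,\Q)\to H^*(Y,\Q)\big).
\]
The second kernel is contained in the first. They are therefore equal, and $z$ is homologically trivial.
\end{proof}

\end{document}
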